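# The log-normal law for the permanent of a random matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_n$ be an $n\times n$ matrix of independent uniform signs. We prove that
$$\frac{\log|\operatorname{per}A_n|-\frac12\log n!+\frac16\log n}{\sqrt{\frac16\log n}}\ \Longrightarrow\ N(0,1).$$
The same law holds for every symmetric subgaussian real entry distribution of variance one, and an analogous law holds for complex entries. In particular, the Gaussian permanent is asymptotically log-normal, as conjectured by Aaronson. The limiting variance is exactly one third of the one for the determinant.

## 1. Introduction

Let $A_n=(\xi_{ij})$ be an $n\times n$ matrix whose entries are independent copies of $\xi$. Antunović [2] found the leading term of $\log\operatorname{per}A_n$ for positive heavy-tailed entries. He pointed out that much less is known for centered entries, where the size of the permanent is decided by cancellation. The best results in that case are the following.

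* **Uniform signs.** Tao and Vu [16] proved that $|\operatorname{per}A_n|=n^{n/2+o(n)}$ with high probability. Chen [4] improved the lower bound to $e^{-Cn}\sqrt{n!}$. Hunter, Kwan and Sauermann [10] showed that all point probabilities are exponentially small.
* **Gaussian entries.** Koehler and Leung [12] proved the Permanent Anticoncentration Conjecture of Aaronson and Arkhipov [1]. This gives $\log|\operatorname{per}A_n|=\frac12\log n!+O_{\mathbb P}(\log n)$.

To my knowledge, neither the coefficient of $\log n$ nor a limit law was known for any centered distribution. Aaronson's conjecture that the Gaussian permanent is asymptotically log-normal is listed as open in [14, §8.4].

We make the following assumption.

**(H)** The variable $\xi$ is subgaussian, has the same law as $-\xi$, and satisfies $\mathbb E|\xi|^2=1$. Either $\xi$ is real, and we set $\beta=1$, or $\xi$ is complex with $\mathbb E\xi^2=0$, and we set $\beta=2$.

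**Theorem 1.** *Assume (H), and put $\sigma_n^2=\frac{2}{3\beta}\log n$. Then*
$$\frac{\log\big(|\operatorname{per}A_n|^2/n!\big)+\sigma_n^2/2}{\sigma_n}\ \Longrightarrow\ N(0,1).$$

In particular, with probability tending to one,
$$|\operatorname{per}A_n|=n^{-1/(6\beta)+o(1)}\sqrt{n!}.$$
For sign matrices this replaces the factor $e^{-Cn}$ of [4] by the sharp power of $n$.

The determinant obeys the same law with $\sigma_n^2=\frac2\beta\log n$; see [13] for real entries and [9] for complex Gaussian entries. So the permanent and the determinant have different typical sizes, although their second and fourth absolute moments agree. For real entries, $|\operatorname{per}A_n/\det A_n|=n^{1/3+o(1)}$ with high probability.

**Outline.** We expose the rows one at a time, as in [16], and follow the sum of squared permanental minors, as in [4]. After normalization this is a martingale. When $m$ rows remain and $m\gg n^{2/3}$, its relative increment has variance about $2/(\beta m)$. We prove this by a cavity expansion in Section 5.

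For the determinant this behaviour continues down to bounded $m$. For the permanent, the last $n^{2/3}$ rows contribute almost nothing, and the factor $1/3$ comes from $\sum_{n^{2/3}<m\le n}1/m\sim\frac13\log n$. To control these last rows, we show that the excess in certain fourth moments is carried by matrices with an outlying singular value (Sections 3 and 4). This step was inspired by Du and Huang [5], who relate the critical Sherrington–Kirkpatrick model to the outlier transition of [3].

## 2. Notation and identities

Throughout, $n$ is large, and $C,c>0$ depend only on the law of $\xi$. We write $L$ for a fixed power of $\log n$ and $\varepsilon_n$ for $\exp(-c\log^3n)$. All four may change from line to line.

An error is *negligible* if it is $O(n^{-D})$ for every $D$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability. These estimates are uniform in all parameters. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.

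Put $M[x,y]=\sum M_{jl}x_j\bar y_l$ and $M[x]=M[x,x]$. Let $x,y$ be independent vectors with i.i.d. entries satisfying (H). The Hanson–Wright inequality [15], whose decoupling proof also covers complex entries, gives
$$\mathbb P\big(|M[x]-\operatorname{tr}M|>s\|M\|_F\big)+\mathbb P\big(|M[x,y]|>s\|M\|_F\big)\le Ce^{-cs}.\tag{1}$$
Let $\kappa=\mathbb E|\xi|^4-1-2/\beta$, which vanishes for Gaussian entries. For Hermitian $W,M$ (real if $\beta=1$), direct expansion gives
$$\operatorname{Cov}(W[x],M[x])=\frac2\beta\operatorname{tr}(WM)+\kappa\sum_jW_{jj}M_{jj}.\tag{2}$$
We also use a theorem of Feldheim and Sodin [8, Corollary V.2.1]. If $G$ is $k\times n$ with $k\le n$ and i.i.d. entries satisfying (H), then for $0<s\le1$,
$$\mathbb P\big(\|G\|^2\ge(\sqrt k+\sqrt n)^2+sn\big)\le Ce^{-cks^{3/2}}.\tag{3}$$

Let $G$ be a $k\times N$ matrix, with $m=N-k\ge0$. Appending rows $u_1,\dots,u_m$ defines a symmetric tensor $\Psi$ through
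$$\frac{\operatorname{per}(G;u_1,\dots,u_m)}{\sqrt{N!}}=\sum\Psi_{j_1\dots j_m}u_{1j_1}\cdots u_{mj_m}.$$
For $0\le p\le m$ and $\alpha,\alpha'\in[N]^p$, set
$$Z=\sum|\Psi_{j_1\dots j_m}|^2,\qquad Q^{(p)}_{\alpha\alpha'}=\sum_{\gamma\in[N]^{m-p}}\Psi_{\alpha\gamma}\overline{\Psi_{\alpha'\gamma}},\qquad F_p=\|Q^{(p)}\|_F^2,\qquad Q=Q^{(1)}.$$
Each $Q^{(p)}$ is positive semidefinite with trace $Z$, so $F_p\le F_0=Z^2$.

For the submatrix $A_{I,J}$ with rows $I$ and columns $J$, we write $Z(I,J)$ and $Q(I,J)$. With $k=|I|$, $N=|J|$ and $(N)_k=N!/(N-k)!$, we have
$$Z(I,J)=\frac1{(N)_k}\sum_{U\subset J,\ |U|=k}|\operatorname{per}A_{I,U}|^2.$$
Define also the positive semidefinite matrix
$$B(I,J)_{ii'}=\frac1{(N)_{k-1}}\sum_{U\subset J,\ |U|=k-1}\operatorname{per}A_{I-i,U}\ \overline{\operatorname{per}A_{I-i',U}}\qquad(i,i'\in I).$$
Let $r_i$ and $c_j$ denote rows and columns, restricted to the relevant indices. For $m\ge1$, expanding the minors along a row or a column gives
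$$Z(I+i,J)=Q(I,J)[r_i],\qquad Z(I,J)=\frac{mZ(I,J-j)+B(I,J-j)[c_j]}N,\tag{4}$$
$$Q(I,J)_{jj}=\frac{Z(I,J-j)}N,\qquad Q(I,J)_{jj'}=\frac{B(I,J-j-j')[c_{j'},c_j]}{N(N-1)}\quad(j\ne j'),\tag{5}$$
$$B(I,J)_{ii}=Z(I-i,J),\qquad B(I,J)_{ii'}=Q(I-i-i',J)[r_{i'},r_i]\quad(i\ne i').\tag{6}$$
In particular, $Z_k=Z([k],[n])$ is a martingale with $Z_0=1$ and $Z_n=|\operatorname{per}A_n|^2/n!$. We regularize $Z$ by writing $Y=Z+1/n$, with the same arguments or subscripts.

## 3. A truncated moment bound for Gaussian matrices

Put
$$q=n^{-1/3}\log^3n,\qquad t_*=\sqrt{n-m}+\sqrt n+n^{-1/6}\log^2n.$$

**Proposition 2.** *Let $G$ be a $k\times N$ standard real ($\beta=1$) or complex ($\beta=2$) Gaussian matrix, with $N\le n$ and $m=N-k$.*

*(a) For $0\le p\le m$ we have $\mathbb EF_p\le n^C(p/m)^p$. The last factor is read as $1$ if $p=0$.*

*(b) If $2\le2p\le m\le n^{2/3}$ and $N\ge n-2\log^3n$, then*
$$\mathbb E\big[F_p\mathbf 1_{\{\|G\|\le t_*\}}\big]\le n^C(Cq^2)^p+\varepsilon_n.$$

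### 3.1. An exact formula

If $\beta=1$, let $\mathcal V$ be the space of complex symmetric $4\times4$ matrices. If $\beta=2$, let $\mathcal V$ be the subspace of matrices $T=\begin{pmatrix}0&T'\\T'^{\top}&0\end{pmatrix}$ with $T'$ of size $2\times2$. Let $\mu$ be the probability measure on $\mathcal V$ with density proportional to $e^{-\|T\|_F^2/2}$. Put
$$h_1=T_{13}T_{24},\qquad h_2=T_{14}T_{23},\qquad h_3=T_{12}T_{34},\qquad h=h_1+h_2+h_3.$$

For a partition $\lambda$, let $\Delta_\lambda=\prod_a\Delta_a^{\lambda_a-\lambda_{a+1}}$, where $\Delta_a$ is the leading $a\times a$ minor. Let $C_\lambda$ be the real or complex zonal polynomial, according to $\beta$. We use three classical facts, from [7, Chapter XI] and [11]. In them, $U,V$ are Haar orthogonal if $\beta=1$ and Haar unitary if $\beta=2$.

* **(Z1)** The polynomials on $\mathcal V$ decompose orthogonally in $L^2(\mu)$ as $\bigoplus\mathcal P_\lambda$, over partitions with at most $4/\beta$ parts. The space $\mathcal P_\lambda$ is spanned by the functions $\Delta_\lambda(gTg^\top)$, $g\in GL_4$, if $\beta=1$, and by $\Delta_\lambda(gT'g')$, $g,g'\in GL_2$, if $\beta=2$. For $S\in\mathcal V$, the $\mathcal P_\lambda$-component of $T\mapsto e^{\operatorname{tr}(ST)/2}$ is $C_\lambda(ST/2)/|\lambda|!$ if $\beta=1$, and $C_\lambda(T'S'^\top)/|\lambda|!$ if $\beta=2$.
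* **(Z2)** $C_\lambda(W)=C_\lambda(I)\,\mathbb E_U\Delta_\lambda(UWU^*)$.
* **(Z3)** For $k\times N$ matrices,
$$\mathbb E_{U,V}\exp\operatorname{tr}\big(UGVM_1^\top+\overline{UGV}M_2^\top\big)=\sum_\lambda c_\lambda C_\lambda(GG^*)C_\lambda(M).$$
Here $M=(M_1+M_2)(M_1+M_2)^\top$ if $\beta=1$, and $M=M_1M_2^\top$ if $\beta=2$. The constant $c_\lambda$ depends only on $\lambda,k,N,\beta$.

Let $\chi(G)=1$ in case (a), and $\chi(G)=\mathbf 1_{\{\|G\|\le t_*\}}$ in case (b). In case (a), let $\widehat\chi$ be the identity operator. In case (b), let it multiply $\mathcal P_\lambda$ by
$$\widehat\chi_\lambda=\frac{\mathbb E[\chi C_\lambda(GG^*)]}{\mathbb E\,C_\lambda(GG^*)}=\frac{\mathbb E[\chi\Delta_\lambda(GG^*)]}{\mathbb E\,\Delta_\lambda(GG^*)}\in[0,1].$$
The second equality follows from (Z2).

**Lemma 3.** *With $f=\widehat\chi(h^k)$,*
$$\mathbb E[\chi F_p]=\frac1{N!^2}\int h_1^{m-p}h_2^p\,f\,\bar h^N\,d\mu.$$

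*Proof.* Complete $G,G,\bar G,\bar G$ to square matrices $G^1,\dots,G^4$. In $m-p$ of the new rows the four matrices receive $(u,v,\bar u,\bar v)$, and in the other $p$ they receive $(u,v,\bar v,\bar u)$. Here $u,v$ are independent standard complex Gaussian vectors, drawn afresh for each row. Averaging $\prod_a\operatorname{per}G^a$ over the new rows gives $N!^2F_p$.

The product $\prod_a\operatorname{per}G^a$ is the coefficient of $\prod_{i,a}x_i^a\prod_{j,a}y_j^a$ in $\exp\sum_a(x^a)^\top G^ay^a$. Let $S$ and $T$ be the projections onto $\mathcal V$ of the matrices $(\sum_{i\le k}x_i^ax_i^b)_{ab}$ and $(\sum_jy_j^ay_j^b)_{ab}$.

Without $\chi$, the factor of the exponential coming from the first $k$ rows has expectation $e^{\operatorname{tr}(ST)/2}$. The law of $G$ and the function $\chi$ are invariant under $G\mapsto UGV$. So by (Z3) and (Z1), inserting $\chi$ applies $\widehat\chi$ to this function of $T$.

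The coefficient of $x^1x^2x^3x^4$ in $e^{x^\top Tx/2}$, $x\in\mathbb C^4$, is $h(T)$. Hence extracting the $x$-coefficient from the first $k$ rows gives $f(T)$. In the same way, each new row gives $h_1(T)$ or $h_2(T)$, according to its type.

Finally, for any polynomial $P$, the coefficient of $\prod y_j^a$ in $P(T)$ equals $\int P\,\bar h^Nd\mu$. It suffices to check this for the generating function $P(T)=e^{\operatorname{tr}(ST)/2}$ with arbitrary $S\in\mathcal V$, and there both sides equal $h(S)^N$. ∎

Put $\rho=\|T\|_F^2/4$, and let $\nu$ be the uniform probability measure on the sphere $\{\rho=1\}$. Under $\mu$, the variable $2\rho$ has the Gamma law of shape $\dim_{\mathbb C}\mathcal V\le10$. Thus $\int\rho^{2N}d\mu\le n^CN!^2$, and by homogeneity
$$\mathbb E[\chi F_p]\le n^C\int|h_1|^{m-p}|h_2|^p\,|f|\,|h|^N\,d\nu.\tag{7}$$
On the sphere, $|h_1|+|h_2|+|h_3|\le1$. Since $\widehat\chi$ is a degree-preserving contraction, $\|f\|_{L^2(\nu)}\le\|h^k\|_{L^2(\nu)}\le1$. Part (a) follows, because $(1-s)^{m-p}s^p\le(p/m)^p$ on $[0,1]$.

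### 3.2. Proof of part (b)

Let $\Lambda=\beta n(1+q)/2$.

**Step 1: if $|\lambda|=2k$ and $\lambda_1\ge\Lambda$, then $\widehat\chi_\lambda\le\varepsilon_n$.**

We have $\Delta_\lambda(GG^*)=\prod_{a\le4}d_a^{2\lambda_a}$, where $d_a$ is the distance from row $a$ to the span of the earlier rows. The $d_a$ are independent. Tilt the law of $G$ by this product. Then rows $5,\dots,k$ remain standard Gaussian and independent of row 1, and $\beta d_1^2/2$ is Gamma of shape $\beta N/2+\lambda_1$. So $d_1^2\ge2n+nq/2$, except with probability $\varepsilon_n$.

Delete rows $2,3,4$ and bidiagonalize, starting from row 1, as in [6]. With $\ell=\lceil n^{1/3}\rceil$, this gives
$$\|G\|\,|x|^2\ge2\sum_{j=0}^{\ell}w_jx_jx_{j+1}\qquad\text{for all }x\in\mathbb R^{\ell+2}.$$
Here $w_0=d_1$, and $w_1,w_2,\dots$ are the norms of independent standard Gaussian vectors of dimensions $k-4,\ N-1,\ k-5,\ N-2,\dots$.

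Take $x_0=2^{-1/2}$ and $x_j=1-(j-1)/\ell$ for $1\le j\le\ell+1$. With $b=(\sqrt{n-m}+\sqrt n)/2$,
$$2\sum_{j\ge0}w_jx_jx_{j+1}-2b|x|^2=(\sqrt2\,w_0-2b)-\frac b\ell+2\sum_{j\ge1}(w_j-b)x_jx_{j+1}.$$
The first term is at least $q\sqrt n/5=n^{1/6}\log^3n/5$, and $b/\ell=O(n^{1/6})$.

For the last sum, note that $\mathbb Ew_j-b=(-1)^j(\sqrt n-b)+O(\ell/\sqrt n)$ and that $x_jx_{j+1}$ is decreasing. So its mean is $O((m+\ell^2)/\sqrt n)=O(n^{1/6})$. By Gaussian concentration, it is within $n^{1/6}\log^2n$ of its mean, except with probability $\varepsilon_n$.

Since $|x|^2\le\ell+1$, we get $\|G\|\ge2b+cn^{-1/6}\log^3n>t_*$ with tilted probability at least $1-\varepsilon_n$. This proves Step 1.

Let $\tilde f$ be the sum of the components of $f$ with $\lambda_1<\Lambda$. By Step 1, we may replace $f$ by $\tilde f$ in (7) at a cost of $\varepsilon_n$.

**Step 2: $\int|\tilde f|^2\,\mathbf 1_{\{\|T\|^2>1+4q\}}\,d\nu\le\varepsilon_n$.**

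A minor is affine under a rank-one perturbation. By (Z1), $\tilde f$ therefore has degree at most $\Lambda$ along every direction $uu^\top$ if $\beta=1$, and along every direction $T'=uv^\top$ if $\beta=2$.

Let $z$ be the standard complex Gaussian coordinate of $\mu$ along such a direction. Consider the probability measure proportional to $|\tilde f|^2d\mu$. Integrating out $\arg z$ and the orthogonal coordinates shows that $|z|^2$ is a mixture of Gamma variables of shape at most $\Lambda+1$.

The supremum of $(2/\beta)|z|^2$ over these directions is $\|T\|^2$. A union bound over a $1/n$-net, which has $n^C$ points, gives $\|T\|^2\le n(1+2q)$ except with probability $\varepsilon_n$.

Under the same measure, $2\rho$ is Gamma of shape $2k+\dim_{\mathbb C}\mathcal V$. So $\rho\ge n(1-q)$ except with probability $\varepsilon_n$. The law of $T/\sqrt\rho$ is proportional to $|\tilde f|^2d\nu$, which has total mass at most 1. This proves Step 2.

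**Step 3: the remaining region.**

The set where $|h|\le1-n^{-2/3}$ contributes at most $\varepsilon_n$ to (7), because of the factor $|h|^N$. By Step 2, it remains to consider $T$ with
$$\|T\|_F^2=4,\qquad\|T\|^2\le1+4q,\qquad|h(T)|\ge1-n^{-2/3}.$$
The first two conditions give $TT^*=I+O(q)$.

Multiply $T$ by a phase so that $h(T)>0$. Let $T^\sharp$ have zero diagonal and $T^\sharp_{ab}=\overline{T_{cd}}$ whenever $\{a,b,c,d\}=\{1,2,3,4\}$. Then
$$\|T-T^\sharp\|_F^2\le8-8h(T)\le8n^{-2/3},$$
so $T=T^\sharp+O(q)$. Consequently
$$(TT^*)_{12}=T_{13}\overline{T_{23}}+T_{14}\overline{T_{24}}+O(q)=2T_{13}T_{14}+O(q).$$
Hence $T_{13}T_{14}=O(q)$, and also $T_{24}T_{23}=\overline{T_{13}T_{14}}+O(q)=O(q)$. Thus $|h_1h_2|\le Cq^2$. Since $m\ge2p$, we get $|h_1|^{m-p}|h_2|^p\le(Cq^2)^p$. Inserting this in (7) proves (b). ∎

## 4. Transfer to general entries

**Proposition 4.** *Let $G$ be $(n-m)\times n$ with i.i.d. entries satisfying (H), and let $m\ge1$.*

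*(a) If $m\ge n^{1/3}$, then w.o.p.*
$$\|Q\|_F\le\frac{Y\log^5n}{\sqrt{\max(m,n^{2/3})}}.$$

*(b) For every $m$, with probability at least $1-n^{-3}$, we have $\|Q\|_F\le Y(C/m+n^{-1/4})$.*

We use Lindeberg's method. Under $\mathbb E_t$, each entry independently has the law of $\xi$ with probability $t$, and is standard Gaussian otherwise. The derivative of an expectation in $t$ is the sum, over all entries, of the change caused by switching that entry from Gaussian to $\xi$.

For a $k\times N$ matrix, view $Q^{(p)}$ as a function of the $(i,j)$ entry $z$:
$$Q^{(p)}=f(z)=f_0+f_1(z)+|z|^2f_2.$$
Here $f_1$ is real-linear. The matrix $Nf_2$ is $Q^{(p)}$ of the submatrix without row $i$ and column $j$, extended by zeros.

The two entry laws have the same moments up to order three. So switching one entry changes $\mathbb E_tF_p$ by $\kappa\,\mathbb E_t\|f_2\|_F^2$. Showing the dimensions explicitly,
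$$\frac d{dt}\mathbb E_tF_p(k,N)=\frac{\kappa k}N\,\mathbb E_tF_p(k-1,N-1).$$
Iterating and using Proposition 2(a), we get for all $N\le n$ and $t\in[0,1]$,
$$\mathbb E_tF_p\le n^C(p/m)^p,\qquad\mathbb E_tZ^2\le n^C.\tag{8}$$

### 4.1. A smooth cutoff

In §4.1 and §4.2 we assume $m\le n^{2/3}$. Pad $G$ with zeros to size $n\times n$, and put
$$H=\frac1{\sqrt n}\begin{pmatrix}0&G\\G^*&0\end{pmatrix},\qquad\omega=\frac{t_*}{\sqrt n}=2+o(1),\qquad R=(\omega-H)^{-1},$$
$$\Gamma=\frac{\operatorname{tr}R}{2n}+n^{-7/4}\operatorname{tr}R^2,\qquad\chi(G)=\frac1{1+\exp\big((\Gamma-\frac54)\log^3n\big)}.$$
If $\|G\|\ge t_*$, set $\Gamma=\infty$ and $\chi=0$. The function $\Gamma$ increases with each singular value of $G$. So zeroing a row or a column can only increase $\chi$.

**Lemma 5.** *For $G$ as in Proposition 4, w.o.p. $\chi(G)\ge1/2$.*

*Proof.* By (3), w.o.p. $R$ is positive definite and $\|R\|\le n^{2/3}$. Put $g=\operatorname{tr}R/(2n)$. Each diagonal block of $R$ has trace $ng$, and $\operatorname{tr}R^2\le2n^{5/3}g$.

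For a column index $j$, Schur's formula gives $1/R_{jj}=\omega-c_j^*R^{(j)}c_j/n$, where $R^{(j)}$ is the resolvent with that index deleted. By interlacing, $\|R^{(j)}\|_F\le\|R\|_F$, and the trace of $R^{(j)}$ over the unpadded row indices is $ng+O(m+\|R\|)$. So (1) gives, w.o.p. for all $j$,
$$1/R_{jj}=2-g+o(1+g).$$
Some column index has $R_{jj}\le g$. Hence $g+1/g\le2+o(1+g)$, which forces $g=1+o(1)$. Therefore $\Gamma=1+o(1)$. ∎

### 4.2. The comparison

**Lemma 6.** *For $G$ as in Proposition 4 and $2\le2p\le m$,*
$$\mathbb E[\chi F_p]\le n^C(Cq^2)^p+\varepsilon_n.$$

*Proof.* For $0\le r\le r_*=\lceil\log^3n\rceil$, let $\phi_r(t)=\mathbb E_t[\chi F_p]$ for a matrix of size $(n-m-r)\times(n-r)$. We claim that
$$\phi_r'\le C(\phi_r+\phi_{r+1})+\varepsilon_n\qquad(r<r_*).\tag{9}$$
Iterating (9), and using (8) at the last level, gives
$$\phi_0(1)\le C\max_r\phi_r(0)+\varepsilon_n+n^CC^{r_*}/r_*!\,.$$
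The lemma then follows from Proposition 2(b).

To prove (9), fix an entry $(i,j)$ with value $z$. Let $G^\circ$ be $G$ with row $i$ and column $j$ zeroed, and put $\chi^\circ=\chi(G^\circ)\ge\chi$. Write $\|f_1\|_F^2=\mathbb E_z\|f_1(z)\|_F^2$.

*Exceptional events.* Given $G^\circ$, each coordinate of $\Psi$ is a linear combination of $O(n^2)$ orthonormal monomials of degree at most two in the removed entries. Let $s$ be the largest modulus of those entries. By Cauchy–Schwarz, $F_p$ and all $\|f_a\|_F^2$ are at most $n^C(1+s)^8\,\mathbb E_t[Z\mid G^\circ]^2$.

By (8), we may therefore discard, at a cost of $\varepsilon_n$, any event whose conditional probability given $G^\circ$ is at most $\varepsilon_n$. We may also discard the event $\Gamma(G^\circ)>3/2$, on which $\chi^\circ\le\varepsilon_n$. So assume $\Gamma(G^\circ)\le3/2$ and $|z|\le\sqrt n/10$.

*Derivatives of the cutoff.* Let $R_0$ be the resolvent with the two indices $i,j$ deleted. Let $V$ consist of the two deleted columns of $H$, restricted to the other indices. Each diagonal block of $R_0$ has trace at most $3n/2$, and $\|R_0\|_F\le2n^{7/8}$. By (1), outside conditional probability $\varepsilon_n$,
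$$\|V^*R_0V\|\le1.6,\qquad\|R_0V\|_F^2\le n^{0.76}.$$
This event does not involve $z$. On it, the Schur complement
$$S(z)=\omega-\frac1{\sqrt n}\begin{pmatrix}0&z\\\bar z&0\end{pmatrix}-V^*R_0V$$
satisfies $S(z)\succeq1/4$. Hence $\|G\|<t_*$, and
$$R=(R_0\oplus0)+US(z)^{-1}U^*,\qquad U=\begin{pmatrix}R_0V\\I_2\end{pmatrix}.$$
Each derivative of $S^{-1}$ in a real coordinate of $z$ gains a factor $O(n^{-1/2})$. So for $0\le a\le4$,
$$|\partial^a(\Gamma(G)-\Gamma(G^\circ))|\le Cn^{-a/2}\Big(n^{-0.24}+n^{-7/4}\big(n^{7/8+0.76}+n^{1.52}\big)\Big)\le n^{-a/2-1/10}.$$
It follows that $\chi^\circ\le2\chi$ and $|\partial^a\chi|\le n^{-a/2}\chi^\circ$.

*Taylor expansion.* By the Leibniz rule,
$$\big|\partial^4\big(\chi\|f\|_F^2\big)\big|\le C(1+|z|^4)\,\chi^\circ\big(n^{-2}\|f_0\|_F^2+n^{-1}\|f_1\|_F^2+\|f_2\|_F^2\big).$$
The cubic Taylor polynomial at $z=0$ has the same mean under both entry laws. Summing over the entries gives
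$$\phi_r'\le C\,\mathbb E_t\big[\chi^\circ\big(\|f_0\|_F^2+n\|f_1\|_F^2+n^2\|f_2\|_F^2\big)\big]+\varepsilon_n.$$

We bound the three terms, writing $N=n-r$. First, $\mathbb E_t[\chi^\circ\|f_2\|_F^2]=\phi_{r+1}/N^2$.

Second, $\mathbb E_t[\chi^\circ F_p]\le2\phi_r+\varepsilon_n$, and $\|f_0+f_2\|_F^2\le\mathbb E_zF_p$ by Jensen's inequality. Together with the first bound, this controls the $f_0$ term.

Third, $Q^{(p)}$ is a matrix-valued quadratic form in row $i$. By sign symmetry, its terms indexed by distinct pairs $\{j,j'\}$, $j\ne j'$, are orthogonal to each other and to the diagonal part. The term $f_1(\xi_{ij})$ is the sum of those whose pair contains $j$. Averaging over row $i$ and summing over the position $j$ therefore gives
$$\sum_j\mathbb E_{\rm row}\|f_1\|_F^2\le2\,\mathbb E_{\rm row}F_p.$$
Let $\chi'$ be the cutoff with only row $i$ zeroed. It does not depend on that row, and $\chi\le\chi'\le\chi^\circ$. By exchangeability of the columns,
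$$\mathbb E_t[\chi^\circ\|f_1\|_F^2]\le2\,\mathbb E_t[\chi'\|f_1\|_F^2]+\varepsilon_n\le\frac4N\mathbb E_t[\chi'F_p]+\varepsilon_n\le\frac8N\phi_r+\varepsilon_n.$$
This proves (9). ∎

### 4.3. Proof of Proposition 4

Let $\zeta=C\log^6n/\max(m,n^{2/3})$ and $1\le p\le\min(m/2,\lceil\log n\rceil)$. Use Lemmas 5 and 6 if $m\le n^{2/3}$, and (8) otherwise. By Markov's inequality, for $\eta>0$,
$$\mathbb P\big(F_p>n^{-2}\eta^{2p}\big)\le n^C(\zeta/\eta^2)^p+\text{negligible}.\tag{10}$$
The constants do not depend on $p$.

Suppose $F_p\le n^{-2}\eta^{2p}$ and $Z>0$. Let $P$ project onto the top $r$ eigenvectors of $Q$. The $m$ copies of $P$, acting on the separate tensor factors, commute. Their joint spectral measure in the unit vector $\Psi/\sqrt Z$ defines $m$ exchangeable $\{0,1\}$-valued variables. Their sum $X$ has mean $m\operatorname{tr}(QP)/Z$. By Jensen's inequality,
$$\Big(\frac{\operatorname{tr}(QP)}Z-\frac pm\Big)_+^p\le\frac{\mathbb E(X)_p}{(m)_p}=\frac{\operatorname{tr}(Q^{(p)}P^{\otimes p})}Z\le\frac{r^{p/2}\eta^p}{nZ}.$$
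Since $Z^{1-1/p}n^{-1/p}\le Y$, we get $\operatorname{tr}(QP)\le Y(p/m+\eta\sqrt r)$. The $r$th eigenvalue of $Q$ is at most $\operatorname{tr}(QP)/r$. Summing the squares gives
$$\|Q\|_F\le CY\big(p/m+\eta\sqrt{\log n}\big).$$

For (a), take $p=\lceil\log n\rceil$ and $\eta^2=\zeta\log n$ in (10). For (b), take $\eta=n^{-0.3}$ and $p$ a large constant. If $m<2p$, then (b) follows from $\|Q\|_F\le Z$. ∎

## 5. The variance of one step

Put $m_0=\lceil n^{2/3}/\log^{10}n\rceil$. In this section $m_0\le m\le n$, and
$$k=n-m,\qquad\eta=m^{-1/2},\qquad s_*=\lceil n^{0.4}\rceil.$$
Without arguments, $Z$, $Y$ and $Q$ refer to $([k],[n])$.

**Lemma 7.** *Suppose $I\subset[k]$ and $J\subset[n]$ each omit at most $s_*$ indices. Then w.o.p.*
$$|Z(I,J)-Z|\le n^{-1/9}Y,\qquad\|Q(I,J)\|_F\le L\eta Y,\qquad\|B(I,J)\|_F\le Ln\eta Y.$$

*Proof.* We use the following observation. Consider a positive martingale with at most $s_*$ steps. Suppose its relative increments are $M_u[x_u]-\operatorname{tr}M_u$, where $x_u$ is a fresh row or column, and $M_u$ is predictable with $\|M_u\|_F\le L\eta$ w.o.p. Stop when this bound first fails, and apply (1) and the martingale Bernstein inequality. Then w.o.p. the relative increments have sum $O(L\eta\sqrt{s_*})$ and sum of squares $O(L\eta^2s_*)$. So the ratio of the final value to the initial value is $1+O(n^{-1/8})$.

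By Proposition 4(a), $\|Q(I',J')\|_F\le L\eta Y(I',J')$ w.o.p. for each pair omitting $O(s_*)$ indices. By (4) and the observation, deleting up to $s_*$ rows from such a pair changes $Y(I',J')$ by a factor $1+O(n^{-1/8})$, w.o.p. Then (6) and (1) give $\|B(I',J')\|_F\le Ln\eta Y(I',J')$ w.o.p.

It remains to compare $Y(I,J)$ with $Y(I,[n])$. Add the missing columns one at a time, $J=J_0\subset\dots\subset J_s=[n]$. Let $X_u$ be the conditional expectation of $Y(I,[n])$ given the columns in $J_u$. By (4) and the formula for $B_{ii}$,
$$X_u=\sum_{I'}\pi_u(I')\,Y(I',J_u),$$
where $\pi_u$ is a deterministic probability measure on sets $I'\subset I$ with $|I\setminus I'|\le s-u$. The increment $X_{u+1}-X_u$ is the centered quadratic form in the new column with matrix
$$\frac1{|J_{u+1}|}\sum_{I'}\pi_{u+1}(I')\,B(I',J_u).$$

The estimates above pass to these averages. Indeed, by (8) and Cauchy–Schwarz, the terms for which they fail have negligible total expectation, while $Y(I,J_u)\ge1/n$. So w.o.p. $X_u\ge Y(I,J_u)/2$, and the displayed matrix has Frobenius norm at most $L\eta X_u$. The observation now gives $X_s/X_0=1+O(n^{-1/8})$. ∎

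We have no useful bounds on moments of $Z$ above the second, so we truncate. Put $\mathbb E^*X=\mathbb E[X\mathbf 1_{\{|X|\le n^{10}\}}]$. We apply this only to variables with $|X|\le n^5$ w.o.p. For these, $\mathbb E^*X$ differs negligibly from $\mathbb E[X\mathbf 1_\Omega]$, for any w.o.p. event $\Omega$ on which $|X|\le n^C$. In particular, $\mathbb E^*$ is linear on the sums below up to negligible errors. We omit these errors from the notation.

Fix $z\in\mathbb C$ with $|z|\le1$ and $\operatorname{Re}z\le0$, and put $w(y)=(ny)^zy^{-2}$. For $y\ge1/n$ and $a\le2$ we have $|w^{(a)}(y)|\le Cy^{-2-a}$.

**Lemma 8.** *Let $x$ be a row or a column of $A_{[k],[n]}$. Let $W\succeq0$ be a function of the other entries, real if $\beta=1$, with $\operatorname{tr}W\le n^3Y^2$ w.o.p. Then*
$$\big|\mathbb E^*[(W[x]-\operatorname{tr}W)\,w(Y)]\big|\le L\eta\,\mathbb E^*[\operatorname{tr}W/Y^2],\tag{11}$$
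$$\mathbb E^*[(W[x]-\operatorname{tr}W)/Y^2]\le L\eta^2\,\mathbb E^*[\operatorname{tr}W/Y^2].\tag{12}$$

*Proof.* By (4), $Y=\bar Y+M[x]-\operatorname{tr}M$, where $\bar Y\ge1/n$ and $M\succeq0$ do not depend on $x$. For row $i$ we have $M=Q([k]-i,[n])$. For column $j$ we have $M=B([k],[n]-j)/n$. By Lemma 7, (1), (5) and (6), w.o.p. $\bar Y=(1+o(1))Y$ and
$$\|M\|_F\le L\eta\bar Y,\qquad\max_lM_{ll}\le C\bar Y/n,\qquad\operatorname{tr}W\le2n^3\bar Y^2.$$

Fix the other entries so that these three bounds hold. Then w.o.p. in $x$ we have $W[x]\le L\operatorname{tr}W$ and
$$w(Y)=w(\bar Y)+w'(\bar Y)(M[x]-\operatorname{tr}M)+O(L\eta^2\bar Y^{-2}).$$
Multiply by $W[x]-\operatorname{tr}W$ and integrate over this event. By (2) and $1/n\le\eta^2$, the result is
$$\frac2\beta\,w'(\bar Y)\operatorname{tr}(WM)+O\big(L\eta^2\operatorname{tr}W/\bar Y^2\big).$$
Now $0\le\operatorname{tr}(WM)\le\|M\|_F\operatorname{tr}W$, which gives (11). When $z=0$ we have $w'<0$, so the first term is nonpositive. This gives (12). ∎

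**Proposition 9.** *Put $e_m=n^{-1/9}m^{-1}+Lnm^{-5/2}$. For $m\ge m_0$,*
$$\mathbb E\Big[(nY)^z\frac{\|Q\|_F^2}{Y^2}\Big]=\frac1m\,\mathbb E\Big[(nY)^z\frac{Z^2}{Y^2}\Big]+O(e_m),\qquad\mathbb E\frac{\|Q\|_F^2}{Y^2}\le\frac3m.$$

*Proof.* For $s\le s_*/4$ with $2s\le k$, put $k_s=k-2s$, $N_s=n-2s$, and
$$u_s=\mathbb E^*\big[\|Q([k_s],[N_s])\|_F^2\,w(Y)\big],\qquad v=\mathbb E[Z^2w(Y)].$$
The weight $w(Y)$ always refers to the full matrix $A_{[k],[n]}$. It is invariant under permutations of the rows and of the columns.

Let $j\ne j'$ and $B=B([k_s],[N_s]-j-j')$. By (5), exchangeability and Lemma 7,
$$u_s=\frac{v+O(n^{-1/9})}{N_s}+\frac{\mathbb E^*\big[|B[c_{j'},c_j]|^2\,w(Y)\big]}{N_s(N_s-1)}.$$
The quantity $|B[c_{j'},c_j]|^2$ is a positive semidefinite form in $c_{j'}$, with trace $|B\bar c_j|^2$. This trace is a positive semidefinite form in $c_j$, with trace $\|B\|_F^2$. Two applications of (11), together with Lemma 7, replace the last numerator by $\mathbb E^*[\|B\|_F^2w(Y)]+O(Ln^2\eta^3)$.

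In the same way, (6) and two applications of (11) to rows give
$$\mathbb E^*[\|B\|_F^2\,w(Y)]=k_s\big(v+O(n^{-1/9})\big)+k_s(k_s-1)\big(u_{s+1}+O(L\eta^3)\big).$$
Put $\theta_s=\frac{k_s(k_s-1)}{N_s(N_s-1)}\le1-m/n$. Since $N_s-k_s=m$, we have $\frac{N_s+k_s-1}{N_s(N_s-1)}=\frac{1-\theta_s}m$. Therefore
$$u_s=(1-\theta_s)\frac{v+O(n^{-1/9})}m+\theta_su_{s+1}+O(L\eta^3).\tag{13}$$

Iterate (13) until $\theta_s=0$ or $s=\lfloor s_*/4\rfloor$. The remainder is negligible, because $s_*m/n\ge n^{0.06}$. The errors $O(L\eta^3)$ add up to $O(L\eta^3n/m)$. Hence $u_0=v/m+O(e_m)$, which is the first claim.

For $z=0$, use (12) in place of (11). Then (13) holds as an upper bound, with $L\eta^4$ in place of $O(L\eta^3)$. Since $v\le1$, we get $u_0\le2/m+Ln/m^3\le3/m$. ∎

## 6. Proof of Theorem 1

Write $Q_k=Q([k],[n])$ and $m=n-k$, and put
$$a_k=\frac{\|Q_k\|_F^2}{Y_k^2}\le1,\qquad\delta_k=\frac{Y_{k+1}}{Y_k}-1=\frac{Q_k[r_{k+1}]-\operatorname{tr}Q_k}{Y_k}.$$
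Given the first $k$ rows, $\delta_k$ has mean zero. By (2), its conditional variance is
$$\frac2\beta a_k+\frac{\kappa}{Y_k^2}\sum_j(Q_k)_{jj}^2\le Ca_k.\tag{14}$$

### 6.1. The main range

For $|z|\le1$ and $\operatorname{Re}z\le0$, let $g_k(z)=\mathbb E(nY_k)^z$. The integrand has modulus at most 1.

Let $m\ge m_0$. By Lemma 7, (5) and (1), w.o.p. $|\delta_k|\le Lm^{-1/2}$ and the $\kappa$ term in (14) is $O(1/n)$. Expand $(1+\delta_k)^z$ to second order and apply Proposition 9:
$$g_{k+1}(z)-g_k(z)=\frac{z(z-1)}{\beta m}\,\mathbb E\Big[(nY_k)^z\frac{Z_k^2}{Y_k^2}\Big]+O\Big(\frac{|z|\,g_k(\operatorname{Re}z)}n+e_m\Big).\tag{15}$$

Put $m_1=\lceil n^{2/3}\log^{C_1}n\rceil$ and $k_1=n-m_1$. Choose the constant $C_1$ so large that
$$\sum_{m_1<m\le n}(m/m_1)^{0.11}e_m\le\log^{-2}n.$$

First take $z=-1/10$. Then (15) gives $g_{k+1}\le(1+0.11/m+C/n)g_k+Ce_m$. Hence, for $k\le k_1$,
$$g_k(-1/10)\le Cn^{-1/10}(n/m_1)^{0.11}+C\log^{-2}n\le C\log^{-2}n.$$
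Also $0\le1-Z_k^2/Y_k^2\le2(nY_k)^{-1/10}$. So for $k\le k_1$, the expectation in (15) equals $g_k(z)+O(\log^{-2}n)$.

Now fix $t\in\mathbb R$ and take $z=it/\sigma_n$. For $k<k_1$, (15) becomes
$$g_{k+1}(z)=\Big(1+\frac{z(z-1)}{\beta m}\Big)g_k(z)+O\Big(\frac1{m\log^2n}+\frac{|z|}n+e_m\Big).$$
The multipliers have modulus at most 1, and the errors sum to $o(1)$. Moreover,
$$\sum_{m_1<m\le n}\frac1{\beta m}=\frac{\sigma_n^2}2+O(\log\log n).$$
Therefore $\mathbb E\,Y_{k_1}^z=\exp(-t^2/2-it\sigma_n/2)+o(1)$. By Lévy's continuity theorem,
$$\frac{\log Y_{k_1}+\sigma_n^2/2}{\sigma_n}\Longrightarrow N(0,1).\tag{16}$$

It remains to show that $\log(Z_n/Y_{k_1})=o_{\mathbb P}(\sqrt{\log n})$.

### 6.2. All but a bounded number of rows

We have three bounds on $a_k$.

* For $m_0\le m\le m_1$, Proposition 9 gives $\mathbb Ea_k\le3/m$.
* For $n^{1/3}\le m<m_0$, Proposition 4(a) gives $a_k\le n^{-2/3}\log^{10}n$ w.o.p.
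* For $m<n^{1/3}$, Proposition 4(b) gives $a_k\le C(m^{-2}+n^{-1/2})$ with probability at least $1-n^{-3}$.

The first bounds sum to $O(\log\log n)$, and the other two sum to $O(1)$. By (14),
$$\sum_{k_1\le k<n}\mathbb E\delta_k^2=O(\log\log n).$$

Fix a large integer $K$. For $m\ge n^{1/3}$, (1) gives $|\delta_k|\le1/2$ w.o.p. By Chebyshev's inequality, the same holds for all $K<m<n^{1/3}$, outside an event of probability $C/K+o(1)$. Outside that event,
$$\Big|\log\frac{Y_{n-K}}{Y_{k_1}}\Big|\le\Big|\sum_{k_1\le k<n-K}\delta_k\Big|+\sum_{k_1\le k<n-K}\delta_k^2=O_{\mathbb P}(\log\log n).\tag{17}$$
Since $\sigma_n^2/2\le\frac13\log n$, (16) and (17) give
$$Z_{n-K}=(1+o(1))Y_{n-K}\ge n^{-0.35}\quad\text{with probability at least }1-C/K-o(1).\tag{18}$$

### 6.3. The last $K$ rows

We first show that, with probability $1-o(1)$,
$$\max_j(Q_k)_{jj}\le n^{-0.38}\qquad\text{for all }n-K\le k<n.\tag{19}$$
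Put $k_0=n-m_0$. For each $j$, consider the martingale $Y_k^{(j)}=Y([k],[n]-j)$ for $k_0\le k<n$. Apply Proposition 4 with $n-1$ columns, and stop the martingale when one of its bounds first fails. This happens with probability $O(n^{-2})$.

As in §6.2, the conditional variances of the relative increments before stopping have deterministic bounds with sum $O(1)$. So the stopped ratio $Y_k^{(j)}/Y_{k_0}^{(j)}$ has bounded second moment. Hence
$$\mathbb P\big(Y_k^{(j)}>n^{0.6}\,Y_{k_0}^{(j)}\big)\le Cn^{-1.2}.$$
By Lemma 7 and Markov's inequality, $\max_jY_{k_0}^{(j)}\le2Y_{k_0}\le n^{0.02}$ with probability $1-o(1)$. A union bound over $j$ and the $K$ values of $k$, together with (5), proves (19).

Next we need a small-ball estimate. Let $M\succeq0$ be deterministic and nonzero, real if $\beta=1$, with $\max_jM_{jj}\le n^{-0.01}\operatorname{tr}M$. For a fresh row $x$ and fixed $0<\gamma<1/2$,
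$$\mathbb P\big(M[x]\le\gamma^2\operatorname{tr}M\big)\le C\sqrt\gamma+o(1),\tag{20}$$
uniformly in $M$.

If $\|M\|\le\gamma\operatorname{tr}M$, then $\|M\|_F^2\le\gamma(\operatorname{tr}M)^2$, and (20) follows from (2) and Chebyshev's inequality. Otherwise, a top unit eigenvector $v$ satisfies $|v_j|^2\le M_{jj}/\|M\|\le n^{-0.01}/\gamma$. Then $\sum v_jx_j$ is asymptotically a standard real or complex Gaussian, by Lindeberg's theorem. Since $M[x]\ge\gamma\operatorname{tr}M\,|\sum v_jx_j|^2$, (20) follows again.

By (18) and (19), we can apply (20) successively to $Z_{k+1}=Q_k[r_{k+1}]$ for the last $K$ rows. This gives
$$\mathbb P\big(Z_n\ge\gamma^{2K}Z_{n-K}>0\big)\ge1-C/K-CK\sqrt\gamma-o(1).$$
In the other direction, $\mathbb P(Z_n>Z_{n-K}/\gamma)\le\gamma$ by Markov's inequality.

Combine these two bounds with (17) and (18). Letting $n\to\infty$, then $\gamma\to0$, then $K\to\infty$, we obtain $\log(Z_n/Y_{k_1})=o_{\mathbb P}(\sqrt{\log n})$. Since $Z_n=|\operatorname{per}A_n|^2/n!$, Theorem 1 follows from (16). ∎
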